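\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Oo}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\NE}{\overline{\mathrm{NE}}}

\begin{document}

\title[Projective Jacobi manifolds with contact leaves]{Projective Jacobi Manifolds with Contact Leaves\\ and the Cone Theorem for Regular Foliations}
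\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify holomorphic Jacobi structures of constant odd rank on projective manifolds. Every such Jacobi manifold is either a bundle of adjoint varieties or the projectivized cotangent bundle of a regular foliation, and in both cases we describe its contact groupoid. The leaves are not assumed to be compact. The proof rests on two results of independent interest. The first, proved with the K\"ahler--Ricci flow, is that the canonical bundle of a foliation with contact leaves of dimension at least three is never nef. The second is Mori's cone theorem for regular foliations of arbitrary rank and codimension.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

A \emph{holomorphic Jacobi manifold} is a complex manifold $X$ with a holomorphic line bundle $L$ whose sheaf of sections carries a Lie bracket of order one in each argument. These manifolds were introduced by Vitagliano and Wade \cite{VW16} in their study of generalized complex geometry in odd dimensions. In \cite{VW17} they proved that the integrable ones correspond to source-simply connected holomorphic contact groupoids. The basic examples are contact manifolds and projectivized duals of Lie algebras. It is natural to ask which other Jacobi manifolds, and which contact groupoids, there are when $X$ is projective.

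A Jacobi manifold is foliated, in general with singularities. Its odd dimensional leaves are contact manifolds and its even dimensional leaves are locally conformally symplectic \cite{Kir76}. When there is a single contact leaf the answer is known. By Kebekus, Peternell, Sommese and Wi\'sniewski \cite{KPSW} and Demailly \cite{Dem02}, a projective contact manifold is either Fano or a projectivized cotangent bundle. Liu \cite{Liu26} extended this to K\"ahler manifolds. Fano contact manifolds are adjoint varieties, by the recent solution of the contact form of the LeBrun--Salamon conjecture \cite{OAI26,HLW26}.

Here we allow a whole foliation by contact leaves, which may be transcendental and dense. Our main result is the following (see Theorem \ref{main} for the full statement).

\begin{theorem*}
Let $X$ be a projective Jacobi manifold whose leaves all have the same odd dimension. Then $X$ is either the bundle of adjoint varieties of a bundle of simple Lie algebras, or the projectivized cotangent bundle $\P(\Hh^*)$ of a regular foliation $\Hh$ on a projective manifold.
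\end{theorem*}

The theorem also determines the leaves of lowest dimension of an \emph{arbitrary} projective Jacobi manifold, whenever that dimension is odd (Corollary \ref{cor:leaves}).

The classification of contact manifolds has two starting points. The canonical bundle is not nef, by Demailly's theorem, and so there are rational curves, by Mori's theorem. Neither carries over to a foliation $\F$. Demailly integrates by parts, and to do so along non-compact leaves one needs an invariant transverse measure, which may not exist. We run the K\"ahler--Ricci flow on one leaf instead. If $K_\F$ is nef, the flow exists forever. On the other hand, the contact condition drives the norm of the contact form to zero in finite time (Theorem \ref{notnef}).

As for rational curves, bend and break along a foliation is available for curves on which $\F$ is ample, and for sufficiently general curves \cite{BM16,Spi20}. An arbitrary $K_\F$-negative curve is of neither kind. The cone theorem is known for foliations of rank one \cite{BM16,CS25}, on threefolds \cite{Spi20}, and for foliations with algebraic leaves \cite{ACSS,CHLX}. To our knowledge it was open beyond these cases, even without singularities. We prove it for all regular foliations (Theorem \ref{cone}).

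\begin{theorem*}
Let $\F$ be a regular foliation on a projective manifold. The $K_\F$-negative extremal rays of the cone of curves are locally discrete, and each is spanned by a rational curve contained in a leaf.
\end{theorem*}

The plan of deducing a cone theorem from subadjunction on a component of a null locus is taken from Cao and H\"oring \cite{CH20}. Subadjunction is due to Kawamata \cite{Kaw98}, and its treatment by residue measures and Bergman kernels goes back to Ohsawa \cite{Ohs01} and to Berndtsson and P\u aun \cite{BP10}. What we add is a subadjunction inequality along the leaves. Its proof is local, so the leaves need not be algebraic.

The paper has four further sections. Section 2 contains preliminaries and examples. In Section 3 we show that $K_\F$ is not nef, and in Section 4 we prove the cone theorem. These two sections are independent. Section 5 contains the classification, where we follow the pattern of \cite{KPSW}, and the description of the contact groupoids. The preprints \cite{OAI26,HLW26} are used only to identify Fano contact leaves with adjoint varieties.

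We assume some familiarity with Mori theory, for which we refer to \cite{Kol96,KM98}. Manifolds are connected, and $\P(E)$ denotes the bundle of lines in $E$.

\section{Jacobi structures with contact leaves}

\subsection{Regular foliations}

Let $X$ be a complex manifold of dimension $n$. A \emph{regular foliation} of rank $m$ is an involutive holomorphic subbundle $\F\subset TX$ of rank $m$. Put $K_\F=\det\F^*$ and $N=TX/\F$. The Bott connection makes $N$ flat along the leaves. Hence the pull-back of $N$ under any holomorphic map tangent to $\F$ is a flat bundle.

An irreducible component $\V$ of the space of rational curves on a projective manifold is \emph{unsplit} if its members do not degenerate to reducible or non-reduced cycles. We write $X_\V$ for the union of its members and $X_{\V,x}$ for the union of those through $x$.

\begin{lemma}\label{curves}
Let $\F$ be a regular foliation of rank $m$ on a projective manifold $X$.
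\begin{enumerate}
\item If a rational curve $C$ is tangent to $\F$, then $K_X\cdot C=K_\F\cdot C$, and all deformations of $C$ are tangent to $\F$.
\item A limit of effective cycles tangent to $\F$ is tangent to $\F$.
\item Let $\V$ be unsplit, with members $C$ tangent to $\F$. For general $x\in X_\V$,
\[
\dim X_\V+\dim X_{\V,x}\ge n-K_\F\cdot C-1,\qquad \dim X_{\V,x}\le m .
\]
In particular $-K_\F\cdot C\le m+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $f:\P^1\to X$ be the normalization of $C$. The bundle $f^*N$ is flat, hence trivial, which gives the equality. It stays trivial under small deformations of $f$. These are then tangent to $\F$, because $\operatorname{Hom}(T\P^1,\Oo)=0$. Tangency is also a closed condition.

(2) A Hermitian metric on $N$ defines a semipositive $(1,1)$-form $\beta$ with kernel $\F$. Let $\omega$ be a K\"ahler form. An effective $d$-cycle $Z$ is tangent to $\F$ iff $\int_Z\beta\wedge\omega^{d-1}=0$, and this integral is continuous in $Z$.

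(3) By (1), the first inequality is that of Ionescu and Wi\'sniewski \cite[IV.2.6]{Kol96}. The second holds because $X_{\V,x}$ lies in the leaf through $x$.
\end{proof}

\subsection{Contact foliations}

We use the notation of \cite{VW17}. A Jacobi structure $(L,J)$ gives a skew-symmetric map $J^\sharp:\mathfrak J^1L\to DL$ from $1$-jets to derivations. Its leaves integrate the distribution $\sigma(\operatorname{im}J^\sharp)$, where $\sigma:DL\to TX$ is the symbol.

\begin{definition}
A \emph{contact foliation} of rank $2r+1$ is a regular foliation $\F$ of that rank together with a holomorphic bundle map $\theta:\F\to L$ to a line bundle, such that $\theta\wedge(d\theta)^r$ vanishes nowhere. Here $d$ is taken along the leaves, in any local frame of $L$.
\end{definition}

Contact foliations of rank $2r+1$ are the same as Jacobi structures all of whose leaves have dimension $2r+1$. Indeed, for such a structure $\F=\sigma(\operatorname{im}J^\sharp)$ is a regular foliation. The rank of $J^\sharp$ is even, so $\operatorname{im}J^\sharp=\sigma^{-1}(\F)$, and $J$ inverts to a holomorphic $L$-valued $2$-form on this bundle. Its contraction with the identity derivation is $\theta\circ\sigma$, where $\theta$ restricts to the contact form of each leaf. Conversely, the Jacobi brackets of the leaves of a contact foliation assemble to a Jacobi bracket on $L$. See \cite{Kir76} and \cite[Section 2.4]{VW17}.

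The section $\theta\wedge(d\theta)^r$ and the form $d\theta|_{\ker\theta}$ give isomorphisms
\begin{equation}\label{KF}
K_\F\simeq L^{-(r+1)},\qquad (\ker\theta)^*\simeq\ker\theta\otimes L^{-1}.
\end{equation}

\subsection{Examples}

\begin{example}[Bundles of adjoint varieties]\label{ex:adjoint}
Let $\mathfrak g$ be a simple complex Lie algebra and $O\subset\mathfrak g^*$ its minimal nilpotent orbit. The \emph{adjoint variety} $O/\C^\times$ is a compact contact leaf of $\P(\mathfrak g^*)$. Let $A\to Y$ be a locally trivial holomorphic bundle of Lie algebras with fiber $\mathfrak g$. The adjoint varieties of the fibers form a submanifold $X\subset\P(A^*)$. They are the leaves of a contact foliation on $X$ with $L=\Oo(1)$.
\end{example}

\begin{example}[Cotangent bundles of foliations]\label{ex:cotangent}
Let $\Hh$ be a regular foliation of rank $r+1$ on $Y$. Let $\varphi:X=\P(\Hh^*)\to Y$ be the projection. Put $\F=(d\varphi)^{-1}\Hh$ and $L=\Oo(1)$, and let $\theta$ be the composition $\F\to\varphi^*\Hh\to L$. This is a contact foliation of rank $2r+1$. Its leaves are the manifolds $\P(T^*\Lambda)$, where $\Lambda$ is a leaf of $\Hh$. Its Poissonization is $\Hh^*\smallsetminus0$ with the linear Poisson structure. Every contact foliation of rank one is of this form, with $Y=X$ and $\Hh=\F$.
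\end{example}

\section{The canonical bundle of a contact foliation}

\subsection{The K\"ahler--Ricci flow on a leaf}

We use the following theorem of Lott and Zhang \cite[Theorem 4.1]{LZ11}, restated for the unnormalized flow. Let $\omega_0$ be a complete K\"ahler metric of bounded curvature. Suppose that for every $T>0$ there is a bounded function $u_T$, with bounded covariant derivatives of each order, such that
\[
\omega_0-T\operatorname{Ric}(\omega_0)+i\partial\bar\partial u_T
\]
is a K\"ahler metric bi-Lipschitz to $\omega_0$. Then the flow $\partial_t\omega_t=-\operatorname{Ric}(\omega_t)$ has a solution for all $t\ge0$. On bounded time intervals it has bounded curvature and is uniformly bi-Lipschitz to $\omega_0$.

\begin{lemma}\label{flow}
Let $\F$ be a regular foliation on a compact K\"ahler manifold $(X,\omega)$, with $K_\F$ nef. Then these hypotheses hold on every leaf $S$, for $\omega_0=\omega|_S$.
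\end{lemma}

\begin{proof}
Since $X$ is compact, $\omega_0$ is complete with bounded curvature. For the same reason, smooth functions on $X$ restrict to functions on $S$ with bounded covariant derivatives. The metric $\omega|_\F$ induces a metric on $K_\F$, whose curvature form $\kappa\in2\pi c_1(K_\F)$ satisfies $\kappa|_S=-\operatorname{Ric}(\omega_0)$. As $K_\F$ is nef, for every $T>0$ there is $u_T\in C^\infty(X)$ such that $\omega+T\kappa+i\partial\bar\partial u_T$ is K\"ahler on $X$. Now restrict to $S$.
\end{proof}

\subsection{Extinction of the contact form}

\begin{theorem}\label{notnef}
Let $(\F,\theta)$ be a contact foliation of rank $2r+1\ge3$ on a compact K\"ahler manifold. Then $K_\F$ is not nef.
\end{theorem}

\begin{proof}
Suppose that it is. Fix a leaf $S$ and let $\omega_t$, $t\ge0$, be the flow on $S$ given by Lemma \ref{flow}. Give $L|_S$ the time dependent metric for which
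\begin{equation}\label{normone}
|\theta\wedge(d\theta)^r|=1 .
\end{equation}
Put $v=|\theta|^2$, where $\theta$ is seen as a holomorphic section of $T^*S\otimes L$. At time $0$, $v$ is the restriction of a continuous function on $X$, so $a=\sup_Sv(\cdot,0)$ is finite. By the bi-Lipschitz bounds, $v$ is bounded on every $S\times[0,T]$.

Let $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$. A holomorphic section $s$ of a Hermitian bundle with mean curvature endomorphism $\mathcal K$ satisfies the Bochner formula
\[
\Delta|s|^2=|\nabla s|^2-\langle\mathcal Ks,s\rangle .
\]
For $TS$ the mean curvature is the Ricci endomorphism, so the flow says that the metric $h$ of $TS$ satisfies $h^{-1}\partial_th=-\mathcal K$. This equation passes to duals, tensor products, determinants and roots of line bundles. It therefore holds for $T^*S\otimes L$, and we get
\begin{equation}\label{heat}
(\partial_t-\Delta)v=-|\nabla\theta|^2 .
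\end{equation}
The maximum principle holds for bounded subsolutions along a complete flow of bounded curvature \cite{Shi97}. Hence $v\le a$ at all times.

The metrics $\omega_t$ are K\"ahler, so their connections have no torsion. In a local frame of $L$ with connection form $\alpha$, the skew-symmetrization of $\nabla\theta$ is thus $d\theta+\alpha\wedge\theta$. Since $\theta\wedge(d\theta+\alpha\wedge\theta)^r=\theta\wedge(d\theta)^r$, Equation \eqref{normone} gives
\[
1\le C\,|\theta|\,|\nabla\theta|^r,
\]
with $C$ depending only on $r$. As $r\ge1$, it follows that $|\nabla\theta|^2\ge b:=(C^2a)^{-1/r}$. By \eqref{heat}, $v+bt$ is a subsolution, so $v+bt\le a$. This is absurd for $t>a/b$.
\end{proof}

\section{The cone theorem for regular foliations}

\subsection{Residues of critical weights}

We begin with a consequence of resolution of singularities. Lebesgue measure is denoted by $d\lambda$.

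\begin{lemma}\label{residue}
Let $W\subset\C^d$ be a domain and $s\ge1$. Let $\Phi(w,z)$ be a holomorphic map from a neighborhood of $W\times0$ in $W\times\C^s$ to $\C^l$, such that $W\times0$ is an irreducible component of $\{\Phi=0\}$. After shrinking $W$ around any given point, there are a rational number $c>0$, an integer $j\ge1$, a proper analytic subset $\Sigma\subset W$ and a continuous function $R>0$ on $W\smallsetminus\Sigma$ with the following property. Put
\[
d\mu_{w,\eps}=\eps^j\,|\Phi(w,z)|^{-2c(1-\eps)}\,d\lambda(z).
\]
For $w$ in a compact subset of $W\smallsetminus\Sigma$ and every small $\eta>0$, the map $\Phi(w,\cdot)$ vanishes on $\{|z|\le\eta\}$ only at $0$, and, as $\eps\to0$,
\begin{enumerate}
\item $\mu_{w,\eps}(|z|<\eta)\to R(w)$, uniformly in $w$;
\item $\int_{|z|<\eta}|g|^2d\mu_{w,\eps}\ge(R(w)-o(1))\,|g(0)|^2$, uniformly in $w$ and in the holomorphic function $g$.
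\end{enumerate}
\end{lemma}

\begin{proof}
Take a log resolution $\pi$ of the ideal of $\Phi$ which is an isomorphism off $\{\Phi=0\}$. Off a proper analytic subset $\Sigma\subset W$ the following hold. Near $(w,0)$ the zero set of $\Phi$ is $W\times0$. Moreover, all intersections of the components $E_i$ of $\pi^{-1}(W\times0)$ are smooth and proper over $W\smallsetminus\Sigma$. So near any point over $(w,0)$ there are coordinates $(w,u)$ in which
\[
\pi^*\big(|\Phi|^{-2c(1-\eps)}d\lambda(z)\big)=\chi_\eps(w,u)\prod_i|u_i|^{2b_i-2c(1-\eps)a_i}\,d\lambda(u).
\]
Here $E_i=\{u_i=0\}$, the integers $a_i\ge1$ and $b_i\ge0$ are the orders of $\Phi\circ\pi$ and of the Jacobian of $\pi$ along $E_i$, and $\chi_\eps$ is positive and smooth in $(\eps,w,u)$.

Put $c=\min(b_i+1)/a_i$, and call $E_i$ critical if it attains the minimum. Let $j$ be the largest number of critical divisors with a common point. In one variable, $\eps|u|^{-2+2a\eps}d\lambda$ tends to $\pi/a$ times the Dirac mass. Hence $\pi^*\mu_{w,\eps}$ tends to a non-zero finite measure on the $j$-fold intersections of critical divisors. A partition of unity shows that its mass $R(w)$ is continuous and that (1) holds.

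The coordinates $z$ vanish on every $E_i$. So the same formula shows that
\[
\vartheta(\kappa):=\sup_{w,\eps}\int_{|z|<\kappa}|z|^2|\Phi|^{-2c(1-\eps)}d\lambda\longrightarrow0\qquad(\kappa\to0).
\]
Let $Q=\int_{|z|<\eta}|g|^2d\mu_{w,\eps}$. Since $\Phi$ is bounded, Cauchy's estimates give $|g(z)-g(0)|^2\le C\eps^{-j}Q|z|^2$ for $|z|\le\eta/2$. For $\kappa\le\eta/2$, the triangle inequality in $L^2(\{|z|<\kappa\},\mu_{w,\eps})$ now yields
\[
|g(0)|\;\mu_{w,\eps}(|z|<\kappa)^{1/2}\le Q^{1/2}\big(1+(C\vartheta(\kappa))^{1/2}\big).
\]
Letting $\eps\to0$ and then $\kappa\to0$ proves (2).
\end{proof}

\subsection{Subadjunction along the leaves}

Let $\F$ be a regular foliation of rank $m$ on a projective manifold $X$. Let $V\subset X$ be a subvariety of dimension $d\ge1$, with normalization $\nu:V^\nu\to V$. The intersection $\F\cap TV$ at general points defines a possibly singular foliation $\F_V$ on $V^\nu$. Its canonical class $K_{\F_V}$ is a Weil divisor class, which is zero if $\F_V$ has rank zero. We omit $\nu^*$ from intersection numbers.

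\begin{proposition}\label{subadj}
Let $M$ be a line bundle on $X$, and suppose that $V\ne X$ is an irreducible component of the base locus of $|M|$. Then there is $c\ge0$ such that
\begin{equation}\label{eq:subadj}
K_{\F_V}\cdot D_2\cdots D_d\le(K_\F+cM)\cdot D_2\cdots D_d
\end{equation}
for all nef $\R$-divisors $D_2,\dots,D_d$ on $V^\nu$.
\end{proposition}

We will use Berndtsson's theorem \cite[Theorem 1.1]{Ber06} in the following form. Let $\mathbb D$ be a disc, $B\subset\C^m$ a ball, $\Psi$ a plurisubharmonic function on $\mathbb D\times B$, and $x:\mathbb D\to B$ a holomorphic map. Then
\begin{equation}\label{bergman}
w\longmapsto-\log\inf\Big\{\int_B|g|^2e^{-\Psi(w,\cdot)}d\lambda\ :\ g\in\Oo(B),\ g(x(w))=1\Big\}
\end{equation}
is subharmonic or identically $-\infty$.

\begin{proof}[Proof of Proposition \ref{subadj}]
Let $k$ be the rank of $\F_V$ and put $s=m-k$. If $s=0$, then $V$ is a union of leaves. Both $V$ and $V^\nu$ are then locally products with a plaque, so $K_{\F_V}=\nu^*K_\F$ and we take $c=0$.

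Assume $s\ge1$. Let $V^\circ\subset V^\nu$ be the open set where $V^\nu$ is smooth and $\F_V$ is regular. Its complement has codimension at least two. We will construct a metric on $K_\F+cM-K_{\F_V}$ that is semipositive on general curves in $V^\circ$.

\smallskip
\emph{Step 1: local models.} Near a point of $V^\circ$ choose coordinates $w=(t,y)\in\C^{d-k}\times\C^k$ in which $\F_V$ is given by $t=\mathrm{const}$. Near its image in $X$ choose coordinates $(\tau,x)\in\C^{n-m}\times\C^m$ in which $\F$ is given by $\tau=\mathrm{const}$. Then
\[
\nu(t,y)=(\tau(t),x(t,y)).
\]
Write a basis of $H^0(X,M)$ in a local frame and substitute $\tau=\tau(t)$. This gives a vector valued holomorphic function $f(t,x)$.

Put $\iota(t,y)=(t,x(t,y))$. Since $\nu$ factors through $\iota$, the map $\iota$ has finite fibers and is generically injective. So there are a connected neighborhood $W$ of our point, a polydisc $T$ and a ball $B\subset\C^m$ such that $\iota:W\to T\times B$ is the normalization of an analytic subset $Z$. Near a general point of $V$, the base locus equals $V$ and $\tau|_V$ has constant rank $d-k$. Hence $Z$ is an irreducible component of $\{f=0\}$.

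By Cartan's theorems there is a universal denominator $\mathfrak c$, that is, a non-zero holomorphic function on $Z$ such that $\mathfrak c\cdot\Oo(W)\subset\iota^*\Oo(T\times B)$. We choose it so that $\iota$ is an isomorphism onto $Z$ where $\mathfrak c\ne0$. Choose also a linear splitting $x=(x',x'')\in\C^k\times\C^s$ with $\det(\partial x'/\partial y)\not\equiv0$. Lemma \ref{residue} applies to
\[
\Phi(w,z)=f\big(t,\,x(w)+(0,z)\big)
\]
and gives $c$, $j$, $\Sigma$ and $R$. Shrinking $W$, $T$ and $B$, we may assume that all functions used below are bounded, and that the ideal of $Z$ is generated by the components of a map $h(t,x)$.

Call $w\in W$ \emph{good} if $w\notin\Sigma$ and neither $\mathfrak c$ nor $\det(\partial x'/\partial y)$ vanishes at $w$. On the good set put
\[
\rho=|\det(\partial x'/\partial y)|^2\,R .
\]

\smallskip
\emph{Step 2: change of coordinates.} Let $w=(t,y)$ be good. On the plaque through $\nu(w)$ we have local coordinates $(y',z)$, given by $x=x(t,y')+(0,z)$. By Lemma \ref{residue}(1) and Fubini's theorem, near $\nu(w)$ in this plaque
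\begin{equation}\label{ohsawa}
\eps^j|f(t,x)|^{-2c(1-\eps)}d\lambda(x)\longrightarrow\rho(t,y')\,d\lambda(y')
\end{equation}
weakly, the limit being carried by $\{z=0\}$. This property determines $c$ and $j$. As $V^\circ$ is connected, they are the same in all local models. It also determines how $\rho$ transforms. If $x,y,f$ are replaced by $\tilde x,\tilde y,f/a$, with $a$ a unit, then
\[
-\log\tilde\rho=-\log\rho-\log\Big|\det\frac{\partial\tilde x}{\partial x}\Big|^2-c\log|a|^2+\log\Big|\det\frac{\partial\tilde y}{\partial y}\Big|^2 .
\]
So the functions $-\log\rho$ are the local weights of a metric on $K_\F+cM-K_{\F_V}$.

By homogeneity and continuity, it suffices to prove \eqref{eq:subadj} for very ample $D_i$. Cover $V^\circ$ by countably many local models. Almost every complete intersection curve $C$ of the $|D_i|$ is smooth, lies in $V^\circ$, and has only a discrete set of non-good points in each model. It remains to prove the following claim, since a line bundle on $C$ with subharmonic weights has non-negative degree.

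\smallskip
\emph{Claim. Let $\mathbb D\subset C\cap W$ be a disc whose points are all good, except possibly the center. Then $-\log\rho$ extends to a subharmonic function on $\mathbb D$.}

\smallskip
\emph{Step 3: auxiliary weights.} Suppose first that $k\ge1$, and fix an integer $q\ge1$. By the choice of $\mathfrak c$ and the binomial formula, there are holomorphic functions $g_1(w,x),\dots,g_k(w,x)$ such that, for $w=(t,y)$,
\[
g_i\big(w,x(t,y')\big)=\mathfrak c(t,y')\,(y_i'-y_i)^q .
\]
For small $\eps,\delta>0$ define plurisubharmonic functions on $\mathbb D\times B$ by
\[
\psi=\frac kq\log\Big(\sum_i|g_i|^2+|h|^2\Big),\qquad
\Psi=(1-\eps)\,c\log|f|^2+(1-\delta)\,\psi .
\]
Let $\|y\|=(\sum|y_i|^{2q})^{1/2q}$, and let $v_q$ be the volume of the unit ball of this norm. Then
\begin{equation}\label{shell}
\delta\int_{a\le\|y\|\le b}\|y\|^{-2k(1-\delta)}d\lambda=v_q\,(b^{2k\delta}-a^{2k\delta}).
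\end{equation}
For good $w$, in the coordinates $(y',z)$ of Step 2, we have $|h|\ge\mathrm{const}\,|z|$. Therefore
\begin{equation}\label{psi}
e^{-\psi}\big|_{z=0}=|\mathfrak c|^{-2k/q}\,\|y'-y\|^{-2k},\qquad
e^{-\psi}\le\mathrm{const}\,\big(\|y'-y\|^{2q}+|z|^2\big)^{-k/q}.
\end{equation}
Let $I_{\eps,\delta}(w)$ be $\eps^j\delta$ times the infimum in \eqref{bergman}, and put $\rho_q=v_q\,\rho\,|\mathfrak c|^{-2k/q}$. We will show that
\begin{align}
\limsup_{\delta\to0}\,\limsup_{\eps\to0}\,I_{\eps,\delta}(w)&\le\rho_q(w)&&\text{for good }w\in\mathbb D,\label{upper}\\
\liminf_{\delta\to0}\,\liminf_{\eps\to0}\,\inf_K\,(I_{\eps,\delta}/\rho_q)&\ge1&&\text{for compact good }K\subset\mathbb D.\label{lower}
\end{align}

\smallskip
\emph{Step 4: the two estimates.} Fix a good $w$. Let $0\le\chi\le1$ be a cut-off function on $B$, equal to $1$ near $x(w)$ and supported in a small set $\{\|y'-y\|<b,\ |z|<\eta\}$. By Lemma \ref{residue}(1), \eqref{psi} and dominated convergence in $y'$,
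\[
\limsup_{\eps\to0}\ \eps^j\!\int_B\chi^2e^{-\Psi}d\lambda\le\int_{\|y'-y\|<b}\rho(t,y')\big(|\mathfrak c|^{2/q}\|y'-y\|^2\big)^{-k(1-\delta)}d\lambda(y').
\]
By \eqref{shell}, $\delta$ times the right hand side tends to $\rho_q(w)$ as $\delta\to0$.

On the support of $\bar\partial\chi$ the function $\psi$ is bounded. H\"ormander's estimate on $B$ therefore gives a solution of $\bar\partial u=\bar\partial\chi$ with
\[
\int_B|u|^2e^{-\Psi}|x-x(w)|^{-2m}d\lambda\le C_1\int_B|\bar\partial\chi|^2e^{-\Psi}d\lambda\le C_2\,\eps^{-j},
\]
where the constants do not depend on $\eps$ or $\delta$. The function $u$ is holomorphic near $x(w)$, so this bound forces $u(x(w))=0$. Thus $g=\chi-u$ is admissible in \eqref{bergman}. Since $\eps^j\delta\int_B|u|^2e^{-\Psi}d\lambda=O(\delta)$, we obtain \eqref{upper}.

For \eqref{lower}, fix $\delta$ and small numbers $0<a<b$. Let $w\in K$, and let $g$ be admissible. Integrate only over $\{a\le\|y'-y\|\le b,\ |z|<\eta\}$. On this set $\psi$ is continuous, and $\eta$ can be taken as small as we like. So Lemma \ref{residue}(2) gives
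\[
\eps^j\!\int_B|g|^2e^{-\Psi}d\lambda\ge(1-o(1))\int_{a\le\|y'-y\|\le b}\frac{|g(x(t,y'))|^2\,\rho(t,y')}{\big(|\mathfrak c|^{2/q}\|y'-y\|^2\big)^{k(1-\delta)}}\,d\lambda(y')
\]
as $\eps\to0$, uniformly in $w$ and $g$. The mean of $|g(x(t,y'))|^2$ over each circle $y'=y+e^{i\phi}\xi$ is at least $1$. Hence, by \eqref{shell},
\[
I_{\eps,\delta}(w)\ge(1-o(1))\;v_q\,(b^{2k\delta}-a^{2k\delta})\min_{\|y'-y\|\le b}\rho\,|\mathfrak c|^{-2k(1-\delta)/q}.
\]
Letting $\eps$, $a$, $\delta$ and $b$ tend to zero, in this order, gives \eqref{lower}.

If $k=0$, take $\psi=0$, omit the factor $\delta$, and put $\rho_q=\rho$. Then \eqref{lower} is Lemma \ref{residue}(2). The proof of \eqref{upper} is the same, because $\int_B|\bar\partial\chi|^2e^{-\Psi}d\lambda$ is now bounded.

\smallskip
\emph{Step 5: proof of the claim.} Take a closed disc in $\mathbb D$ whose boundary is good. Let $H$ be the harmonic function on it with boundary values $-\log\rho_q$. By \eqref{lower}, we have $-\log I_{\eps,\delta}\le H+o(1)$ on the boundary. By Berndtsson's theorem the same holds inside. Then \eqref{upper} gives $-\log\rho_q\le H$ at all good interior points.

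Thus $-\log\rho+(2k/q)\log|\mathfrak c|$ is bounded at good points by the Poisson integral of its boundary values. Letting $q\to\infty$, the same is true of $-\log\rho$. So $-\log\rho$ is subharmonic off the center of $\mathbb D$ and bounded above near the center. The claim follows.
\end{proof}

\subsection{Rational curves in the leaves}

We need two known results.
\begin{itemize}
\item[$\triangleright$] \emph{Nakamaye's theorem} \cite[Corollary 5.6]{ELMNP}. The augmented base locus $\mathbf B_+(D)$ of a nef $\R$-divisor on a projective manifold is the union of the positive dimensional subvarieties $V$ with $D^{\dim V}\cdot V=0$. Consequently each of its irreducible components has this property.
\item[$\triangleright$] \emph{Miyaoka's bend and break}, in the form \cite[Corollary 2.28]{Spi20}. Let $\mathcal E$ be a foliation on a normal projective variety of dimension $d$. Let $D_1,\dots,D_d$ be nef $\R$-divisors with $D_1\cdots D_d=0$ and $K_{\mathcal E}\cdot D_2\cdots D_d<0$. Then through a general point there is a rational curve $C$ tangent to $\mathcal E$ with $D_1\cdot C=0$.
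\end{itemize}

\begin{proposition}\label{key}
Let $\F$ be a regular foliation of rank $m$ on a projective manifold $X$. Let $A$ be an ample $\R$-divisor such that $D=K_\F+A$ is nef but not ample. Then there is a rational curve $C$ tangent to $\F$ with $D\cdot C=0$ and $0<-K_\F\cdot C\le m+1$.
\end{proposition}

\begin{proof}
If $D$ is not big, put $V=X$. Otherwise let $V$ be a component of $\mathbf B_+(D)$. In both cases $d=\dim V\ge1$ and $D^d\cdot V=0$. Let $e<d$ be the largest integer with $D^e\cdot A^{d-e}\cdot V>0$, and consider the class $\gamma=D^e\cdot A^{d-e-1}$ on $V^\nu$. Then $D\cdot\gamma=0$ and $A\cdot\gamma>0$, so $K_\F\cdot\gamma<0$.

We claim that $K_{\F_V}\cdot\gamma<0$. This is clear if $V=X$. Otherwise, by the definition of $\mathbf B_+(D)$, it is the base locus of a line bundle $M\equiv p(D-A')$, for some $p>0$ and some ample $A'$. Then $M\cdot\gamma\le pD\cdot\gamma=0$, and the claim follows from Proposition \ref{subadj}.

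Bend and break for $\F_V$ now gives a rational curve $C\subset X$ tangent to $\F$ with $D\cdot C=0$. Among all such curves choose one of least $A$-degree. Since $D$ is nef, Lemma \ref{curves}(1),(2) shows that it belongs to an unsplit family. So $-K_\F\cdot C\le m+1$ by Lemma \ref{curves}(3). Finally, $-K_\F\cdot C=A\cdot C>0$.
\end{proof}

\begin{theorem}\label{cone}
Let $\F$ be a regular foliation of rank $m$ on a projective manifold $X$. There are countably many rational curves $C_i$ tangent to $\F$, with $0<-K_\F\cdot C_i\le m+1$, such that
\[
\NE(X)=\NE(X)_{K_\F\ge0}+\sum_i\R_{\ge0}[C_i].
\]
The rays $\R_{\ge0}[C_i]$ are locally discrete in the half space $K_\F<0$. Every $K_\F$-negative extremal ray is spanned by some $C_i$ and is $K_X$-negative. In particular it can be contracted.
\end{theorem}

\begin{proof}
Choose one curve $C_i$ in each numerical class of rational curves tangent to $\F$ with $0<-K_\F\cdot C\le m+1$. Let $A$ be ample and $\eps>0$. If $(K_\F+\eps A)\cdot C_i<0$, then $A\cdot C_i<(m+1)/\eps$, which leaves finitely many classes. This gives local discreteness. As in the proof of \cite[Theorem 1.24]{KM98}, it also shows that the cone $\mathcal C$ on the right hand side is closed.

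Suppose $\mathcal C\ne\NE(X)$. Take an $\R$-divisor which is positive on $\mathcal C\smallsetminus0$ and negative somewhere on $\NE(X)$. Adding a multiple of $A$, we get a divisor $D$ which is nef, not ample, and positive on $\mathcal C\smallsetminus0$. Thus $K_\F$ is negative on every non-zero class of $\NE(X)$ on which $D$ vanishes. By Kleiman's criterion, $tD-K_\F$ is ample for $t\gg0$. Proposition \ref{key} then gives some $C_i$ with $D\cdot C_i=0$, a contradiction.

The remaining statements follow from Lemma \ref{curves}(1) and the contraction theorem \cite[Theorem 3.7]{KM98}.
\end{proof}

\section{Classification and integration}

\subsection{Contact lines}

Let $(\F,\theta)$ be a contact foliation of rank $2r+1\ge3$ on a projective manifold $X$. By Theorems \ref{notnef} and \ref{cone}, there is a $K_\F$-negative extremal ray $\mathsf R$ spanned by a rational curve tangent to $\F$. Let $\varphi:X\to Y$ be its contraction. By Lemma \ref{curves}(1) and \eqref{KF},
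\begin{equation}\label{index}
-K_X\cdot C=(r+1)\,L\cdot C\qquad\text{for all }[C]\in\mathsf R,
\end{equation}
and $L$ is $\varphi$-ample. A \emph{line} will be a rational curve tangent to $\F$, with class in $\mathsf R$ and $L$-degree one.

\begin{lemma}\label{lines}
For every $x\in X$, the union $X_x$ of the lines through $x$ has dimension at most $r$.
\end{lemma}

\begin{proof}
Lines form a bounded family. So $X_x$ is covered by the images of finitely many morphisms $f:Z\times\P^1\to X$, where $Z$ is smooth, each $f(z,\cdot)$ parametrizes a line, and $f(z,0)=x$. Such a morphism maps into the leaf through $x$, so $f^*\theta$ is a $1$-form with values in $f^*L$. It vanishes on vectors tangent to $\P^1$, since $H^0(\P^1,\Omega^1(1))=0$.

Near $Z\times0$, in a frame of $L$ at $x$, we can thus write $f^*\theta=\sum a_i(z,u)\,dz_i$, where $u$ is the coordinate on $\P^1$. At $u=0$ we have $\partial_{z_i}f=0$. Hence, at $u=0$,
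\[
a_i=0,\qquad\partial_ua_i=d\theta(\partial_uf,\partial_{z_i}f)=0 .
\]
But $a_i(z,\cdot)$ represents a section of $\Oo_{\P^1}(1)$, so it vanishes identically. Therefore $f^*\theta=0$ and $f^*d\theta=0$. The image of $df$ is then isotropic in $\ker\theta$, and has dimension at most $r$.
\end{proof}

\subsection{The contraction}

\begin{proposition}\label{fiber}
A general fiber $P$ of $\varphi$ is tangent to $\F$. Either it is a leaf, or $(P,L|_P)\simeq(\P^r,\Oo(1))$.
\end{proposition}

\begin{proof}
Among the rational curves tangent to $\F$ with class in $\mathsf R$, choose one of least $L$-degree $\ell$. Since $\mathsf R$ is extremal, Lemma \ref{curves} shows that this curve belongs to an unsplit family $\V$, and that
\[
\dim X_\V+\dim X_{\V,x}\ge n+(r+1)\ell-1 .
\]
We always have $\dim X_{\V,x}\le2r+1$. If $\ell=1$, then $\dim X_{\V,x}\le r$ by Lemma \ref{lines}. In both cases $X_\V=X$. So $P$ has positive dimension, and $-K_P\equiv(r+1)L|_P$ by \eqref{index}.

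By \cite[IV.4.16]{Kol96}, there is a proper morphism $X^\circ\to Z^\circ$, defined on a dense open subset of $X$, whose fibers are the classes of points joined by chains of curves from $\V$. Each class lies in a leaf and in a fiber of $\varphi$. Suppose that the general class is smaller than $P$. Take the closure of the preimage of a suitable hypersurface in $Z^\circ$. This is an effective divisor that meets $P$, does not contain $P$, and is disjoint from a general curve of $\V$. It is zero on $\mathsf R$, so its restriction to $P$ is effective, non-zero and numerically trivial. This is impossible. Hence $P$ lies in a leaf.

If $\dim P=2r+1$, then $P$ is that leaf. Otherwise there is a holomorphic function $g$ near $\varphi(P)$ such that $\alpha=d(g\circ\varphi)|_\F$ is a non-zero section of $\F^*|_P$. Since $H^0(P,L^{-1})=0$, the restriction of $\alpha$ to $\ker\theta$ is non-zero. By \eqref{KF} it gives a non-zero section of $TX|_P\otimes L^{-1}$. The normal bundle of $P$ is trivial, so this section lies in $TP\otimes L^{-1}$.

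By Wahl's theorem \cite{Wah83}, a polarized manifold with $H^0(TP\otimes L^{-1})\ne0$ is $(\P^k,\Oo(1))$ or $(\P^1,\Oo(2))$. As $-K_P\equiv(r+1)L|_P$ and $r\ge1$, only $(\P^r,\Oo(1))$ is possible.
\end{proof}

\begin{proposition}\label{fano}
If $P$ is a leaf, then $Y$ is smooth and $\varphi$ is a submersion. Its fibers are the leaves of $\F$, and they are Fano.
\end{proposition}

\begin{proof}
The inclusion $\F\subset\ker d\varphi$ holds generically, so $\varphi$ is constant on every leaf. Every point of $X$ lies on a limit of general fibers. By Lemma \ref{curves}(2), the components of such a limit are compact leaves. So all leaves are compact. They are Fano, because $L$ is $\varphi$-ample, and hence simply connected.

By Reeb stability, the leaf space $Y'$ is a compact complex manifold and $\varphi':X\to Y'$ is a submersion. The map $\varphi$ factors through $\varphi'$. If $\omega$ is a K\"ahler form on $X$, then the fiber integral $\varphi'_*(\omega^{2r+2})$ is a K\"ahler form on $Y'$. The class of its pull-back vanishes on one curve of $\mathsf R$, hence on all of them. So $\varphi'$ contracts the fibers of $\varphi$. Thus $Y'\to Y$ is bijective, and it is an isomorphism because $Y$ is normal.
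\end{proof}

\begin{proposition}\label{scroll}
If $(P,L|_P)\simeq(\P^r,\Oo(1))$, then $Y$ is smooth and $(X,\F,\theta)$ is as in Example \ref{ex:cotangent}, for a regular foliation $\Hh$ on $Y$.
\end{proposition}

\begin{proof}
Let $Y'$ be the normalization of the closure of the family of general fibers in the Chow variety of $X$. Let $\mathcal U\to Y'$ be the normalized universal family. The evaluation map $\mathcal U\to X$ is birational.

Each cycle of the family lies in a fiber of $\varphi$ and has $L$-degree one, so it is irreducible and reduced. Any two of its points are joined by a limit of lines. This limit is again a line, by its degree and by Lemma \ref{curves}(2). So every cycle through a point $x$ is contained in $X_x$. By Lemma \ref{lines} there are only finitely many such cycles. Hence $\mathcal U\to X$ is finite and birational, so it is an isomorphism. The resulting morphism $X\to Y'$ has connected fibers and contracts exactly the curves in $\mathsf R$. Therefore it is $\varphi$, and all fibers of $\varphi$ have dimension $r$.

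Fujita's lemma \cite[Lemma 2.12]{Fuj87} states that an equidimensional morphism from a polarized manifold onto a normal variety, with general fiber $(\P^r,\Oo(1))$, has smooth base and is a projective bundle. We apply it to the twist of $L$ by a sufficiently ample bundle from $Y$. It gives $(X,L)=(\P(E^*),\Oo(1))$, where $E=\varphi_*L$ has rank $r+1$.

All fibers of $\varphi$ are tangent to $\F$, so $N$ is trivial on them. The quotient $\varphi^*TY\to N$ is then constant along the fibers. Hence $\F=(d\varphi)^{-1}\Hh$ for a subbundle $\Hh\subset TY$ of rank $r+1$, which is involutive because $\F$ is. Since $H^0(\P^r,\Omega^1(1))=0$, the form $\theta$ factors through a surjection $\varphi^*\Hh\to L$. This induces a map $\Hh\to E$. At each point of $Y$ its image is a base point free subspace of $H^0(\P^r,\Oo(1))$, hence the whole space. So $\Hh\simeq E$, and under this isomorphism $\theta$ is the tautological form.
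\end{proof}

\subsection{Jacobi manifolds and their contact groupoids}

We can now state and prove the main result.

\begin{theorem}\label{main}
Let $X$ be a projective manifold and $(L,J)$ a holomorphic Jacobi structure on it, all of whose leaves have dimension $2r+1$. Then there is a projective manifold $Y$ such that one of the following holds.
\begin{enumerate}
\item $(X,L,J)$ is the bundle of adjoint varieties of a locally trivial bundle of simple Lie algebras over $Y$, as in Example \ref{ex:adjoint}. Over a trivializing open set $U\subset Y$, its source-simply connected contact groupoid is
\[
\big(\Pi_1(O)\times T^*U\big)/\C^\times,
\]
where $\Pi_1(O)$ is the fundamental groupoid of the minimal nilpotent orbit.
\item $(X,L,J)$ is $\P(\Hh^*)$ for a regular foliation $\Hh$ of rank $r+1$ on $Y$, as in Example \ref{ex:cotangent}. Let $G$ be the holonomy groupoid of $\Hh$. Then $(X,L,J)$ is integrated by the open subset of $\P(T^*G)$ where the source and the target of $T^*G\rightrightarrows\Hh^*$ are both non-zero.
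\end{enumerate}
In both cases the contact groupoid is Hausdorff.
\end{theorem}

\begin{proof}
For $r=0$ we are in case (2), by Example \ref{ex:cotangent}. Let $r\ge1$. By Propositions \ref{fiber}, \ref{fano} and \ref{scroll}, either $X=\P(\Hh^*)$, or the leaves are the fibers of a submersion $\varphi:X\to Y$ and are Fano contact manifolds.

In the latter case each fiber, with its contact structure, is the adjoint variety of a simple Lie algebra \cite{OAI26,HLW26}. That Lie algebra is the space of sections of $L$ on the fiber, with the Jacobi bracket. By Kodaira vanishing, $A=\varphi_*L$ is a vector bundle with these spaces as its fibers. The bracket is $\Oo_Y$-linear, because functions from $Y$ are constant on the leaves. Simple Lie algebras are rigid, so $A$ is locally trivial as a bundle of Lie algebras. The evaluation map embeds $X$ into $\P(A^*)$ as the bundle of adjoint varieties.

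For the groupoids we use the homogenization scheme of \cite[Section 4]{VW17}. It turns a symplectic groupoid of the Poissonization $L^*\smallsetminus0$, with a principal $\C^\times$-action by automorphisms that has weight one on the symplectic form, into a contact groupoid of $(X,L,J)$.

In case (2) the Poissonization is $\Hh^*\smallsetminus0$. It is integrated by the restriction of the cotangent groupoid $T^*G\rightrightarrows\Hh^*$ \cite{Mac05}, on which $\C^\times$ acts by scaling. The groupoid $G$ is Hausdorff because $\Hh$ is analytic \cite{Win83}.

In case (1) the Poissonization over $U$ is the product of the symplectic manifold $O$ with the zero Poisson structure on $U$. Its source-simply connected symplectic groupoid is $\Pi_1(O)\times T^*U$. The sets $\varphi^{-1}(U)$ are unions of leaves, so these groupoids glue, by uniqueness of source-simply connected integrations. The result is a fiber bundle over $Y$ with Hausdorff fibers.
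\end{proof}

The theorem also applies to Jacobi structures whose rank is not constant.

\begin{corollary}\label{cor:leaves}
Let $(L,J)$ be any holomorphic Jacobi structure on a projective manifold. Let $S$ be an odd dimensional leaf whose Zariski closure contains no leaf of smaller dimension. Then $S$ is contactomorphic to an adjoint variety, or to $\P(T^*\Lambda)$ for a leaf $\Lambda$ of a regular foliation on a projective manifold.
\end{corollary}

\begin{proof}
The structure $J$ is algebraic. Hence Hamiltonian vector fields are tangent to the Zariski closure $V$ of $S$, and to its singular locus. So $V$ is a union of leaves and $S$ lies in its smooth part. By semicontinuity of the rank and the hypothesis, all leaves in $V$ have the dimension of $S$. Thus $V$ is locally the product of a plaque and an analytic space.

The functorial resolution $V'\to V$ commutes with smooth morphisms \cite[Chapter 3]{Kol07}, so it respects these local products. The leaves and their contact forms therefore lift to a contact foliation on $V'$, which has $S$ as a leaf. Now apply Theorem \ref{main} to $V'$.
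\end{proof}

\begin{remark}
Two questions remain. Theorem \ref{notnef} holds on compact K\"ahler manifolds, but Sections 4 and 5 use projectivity. In view of \cite{Liu26} we expect Theorem \ref{main} to hold in the K\"ahler case, and we have not proved this. Secondly, we say nothing about even dimensional leaves. That case includes regular Poisson structures, for which we refer to \cite{DPPT}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ACSS} F.~Ambro, P.~Cascini, V.~V.~Shokurov, C.~Spicer, \emph{Positivity of the moduli part}, arXiv:2111.00423.

\bibitem{Ber06} B.~Berndtsson, \emph{Subharmonicity properties of the Bergman kernel and some other functions associated to pseudoconvex domains}, Ann. Inst. Fourier \textbf{56} (2006).

\bibitem{BP10} B.~Berndtsson, M.~P\u aun, \emph{Bergman kernels and subadjunction}, arXiv:1002.4145.

\bibitem{BM16} F.~Bogomolov, M.~McQuillan, \emph{Rational curves on foliated varieties}, in: Foliation Theory in Algebraic Geometry, Springer, 2016.

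\bibitem{CH20} J.~Cao, A.~H\"oring, \emph{Rational curves on compact K\"ahler manifolds}, J. Differential Geom. \textbf{114} (2020).

\bibitem{CS25} P.~Cascini, C.~Spicer, \emph{Foliation adjunction}, Math. Ann. (2025).

\bibitem{CHLX} G.~Chen, J.~Han, J.~Liu, L.~Xie, \emph{Minimal model program for algebraically integrable foliations and generalized pairs}, arXiv:2309.15823.

\bibitem{Dem02} J.-P.~Demailly, \emph{On the Frobenius integrability of certain holomorphic $p$-forms}, in: Complex Geometry (G\"ottingen, 2000), Springer, 2002.

\bibitem{DPPT} S.~Druel, J.~V.~Pereira, B.~Pym, F.~Touzet, \emph{Numerically flat foliations and holomorphic Poisson geometry}, arXiv:2411.08806.

\bibitem{ELMNP} L.~Ein, R.~Lazarsfeld, M.~Musta\c t\u a, M.~Nakamaye, M.~Popa, \emph{Restricted volumes and base loci of linear series}, Amer. J. Math. \textbf{131} (2009).

\bibitem{Fuj87} T.~Fujita, \emph{On polarized manifolds whose adjoint bundles are not semipositive}, in: Algebraic Geometry, Sendai 1985, Adv. Stud. Pure Math. \textbf{10}, 1987.

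\bibitem{HLW26} Z.~Hu, K.~Liu, X.~Wan, \emph{Transverse rational curves and the homogeneity of contact Fano manifolds}, arXiv:2610.38736.

\bibitem{Kaw98} Y.~Kawamata, \emph{Subadjunction of log canonical divisors, II}, Amer. J. Math. \textbf{120} (1998).

\bibitem{KPSW} S.~Kebekus, T.~Peternell, A.~J.~Sommese, J.~A.~Wi\'sniewski, \emph{Projective contact manifolds}, Invent. Math. \textbf{142} (2000).

\bibitem{Kir76} A.~A.~Kirillov, \emph{Local Lie algebras}, Russian Math. Surveys \textbf{31} (1976).

\bibitem{Kol96} J.~Koll\'ar, \emph{Rational Curves on Algebraic Varieties}, Springer, 1996.

\bibitem{Kol07} J.~Koll\'ar, \emph{Lectures on Resolution of Singularities}, Princeton Univ. Press, 2007.

\bibitem{KM98} J.~Koll\'ar, S.~Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge Univ. Press, 1998.

\bibitem{Liu26} J.~Liu, \emph{Compact K\"ahler contact manifolds}, arXiv:2604.26425.

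\bibitem{LZ11} J.~Lott, Z.~Zhang, \emph{Ricci flow on quasiprojective manifolds}, Duke Math. J. \textbf{156} (2011).

\bibitem{Mac05} K.~C.~H.~Mackenzie, \emph{General Theory of Lie Groupoids and Lie Algebroids}, Cambridge Univ. Press, 2005.

\bibitem{Ohs01} T.~Ohsawa, \emph{On the extension of $L^2$ holomorphic functions V}, Nagoya Math. J. \textbf{161} (2001).

\bibitem{OAI26} OpenAI, \emph{Contact Fano manifolds and the LeBrun--Salamon conjecture}, preprint, 2026, github.com/openai/math.

\bibitem{Shi97} W.-X.~Shi, \emph{Ricci flow and the uniformization on complete noncompact K\"ahler manifolds}, J. Differential Geom. \textbf{45} (1997).

\bibitem{Spi20} C.~Spicer, \emph{Higher-dimensional foliated Mori theory}, Compos. Math. \textbf{156} (2020).

\bibitem{VW16} L.~Vitagliano, A.~Wade, \emph{Holomorphic Jacobi manifolds}, arXiv:1609.07737.

\bibitem{VW17} L.~Vitagliano, A.~Wade, \emph{Holomorphic Jacobi manifolds and holomorphic contact groupoids}, arXiv:1710.03300.

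\bibitem{Wah83} J.~M.~Wahl, \emph{A cohomological characterization of $\P^n$}, Invent. Math. \textbf{72} (1983).

\bibitem{Win83} H.~E.~Winkelnkemper, \emph{The graph of a foliation}, Ann. Global Anal. Geom. \textbf{1} (1983).

\end{thebibliography}

\end{document}
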